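# The best constant in the strengthened Hanna Neumann inequality for virtually free groups, free products, and groups acting on trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a group act on a tree with finite edge stabilisers. We show that its subgroups satisfy the strengthened Hanna Neumann inequality with constant $1/\mu$, where $\mu$ is the infimum of the positive ranks of subgroups, and that no smaller constant works. This determines the best constant for every virtually free group and proves the Dicks–Ivanov conjecture on free products. It also extends the Klyachko–Zakharov theorem on virtually free products from left-orderable to arbitrary torsion-free factors.

## 0. Introduction

Throughout, $A$ and $B$ are subgroups of a group $G$, the set $S\subseteq G$ contains exactly one element of each double coset $AsB$, and $0\cdot\infty=0$. For a free group $H$, put $\overline{\rm rk}(H)=\max(0,\operatorname{rank}H-1)$. We start from the former strengthened Hanna Neumann conjecture.

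**Friedman–Mineyev theorem** [Fr14], [Mi12a], [Mi12b]. *If $G$ is free, then*
$$\sum_{s\in S}\overline{\rm rk}(A\cap sBs^{-1})\le\overline{\rm rk}(A)\cdot\overline{\rm rk}(B).$$

For a virtually free group $H$, put $\overline{\rm rk}(H)=\overline{\rm rk}(K)/|H{:}K|$, where $K$ is a free subgroup of finite index. Following earlier estimates in [Za14], [ASS15] and [KP20], Klyachko and Zakharov [KZ21] proved that, if $G$ has a free subgroup $F$ of finite index, then the inequality holds with an additional factor $|G{:}F|$. That factor is exact for some groups. We find the exact factor for every group.

**Theorem on virtually free groups.** *Let $G$ have a nonabelian free subgroup $F$ of finite index, and let $\mu$ be the least positive value of $\overline{\rm rk}$ on the subgroups of $G$. Then*
$$\sum_{s\in S}\overline{\rm rk}(A\cap sBs^{-1})\le\frac1\mu\cdot\overline{\rm rk}(A)\cdot\overline{\rm rk}(B),$$
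*with equality for some nonabelian free subgroups $A$ and $B$ of finite rank. The constant $1/\mu$ exceeds neither $|G{:}F|$ nor twice the largest order of a finite subgroup of $G$.*

For example, if $G=C_p*C_{p'}$ for odd primes $p<p'$, then $|G{:}F|\ge pp'$, while $1/\mu=p/(p-2)$.

Now let $G$ be a free product of groups $G_i$. A subgroup $H$ has a Kurosh decomposition consisting of a free group $H_0$ and some number $n$ of nontrivial subgroups of conjugates of the $G_i$. Its *reduced Kurosh rank* is $\overline{\rm Kr}(H)=\max(0,\,n+\operatorname{rank}H_0-1)$. Define two constants:

- $\theta=q/(q-2)$, where $q$ is the least order greater than two of a finite subgroup of $G$, and $\theta=1$ if there is no such subgroup;
- $\beta=2$ if $G$ contains an involution, and $\beta=1$ otherwise.

Dicks and Ivanov [DI08] considered subgroups that meet the conjugates of the factors trivially. They proved that, apart from degenerate cases, the best constant for such subgroups lies between $\beta\theta$ and $2\theta$, and they conjectured that it equals $\beta\theta$. Ivanov [Iv08] obtained the constant $2\theta$ for Kurosh ranks. For groups without involutions, the conjecture was established in special cases [DI10] and for left-orderable factors [AMS14], [Iv17]. We prove it in full, for all subgroups.

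**Theorem on free products.** *In any free product,*
$$\sum_{s\in S}\overline{\rm Kr}(A\cap sBs^{-1})\le\beta\theta\cdot\overline{\rm Kr}(A)\cdot\overline{\rm Kr}(B).$$
*In particular, the constant is $1$ if the factors are torsion-free.*

Finally, let $G$ contain a free product $F$ of groups $G_i$ as a subgroup of finite index. For $H\subseteq G$, put
$$\mathbf r(H)=\sum_{FgH}\overline{\rm Kr}(F\cap gHg^{-1}),$$
where the sum is over double cosets. For torsion-free factors this is the *total virtual reduced Kurosh rank* of [KZ21], with the terms of its definition grouped by double cosets. The main theorem of [KZ21] is the case of left-orderable factors in the next statement.

**Theorem on virtually free products.** *If all $G_i$ are torsion-free, then*
$$\sum_{s\in S}\mathbf r(A\cap sBs^{-1})\le\mathbf r(A)\cdot\mathbf r(B).$$
*For arbitrary $G_i$, the same holds with the additional factor $\beta\theta$ computed for $F$.*

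The last constant depends on $F$ only, and we do not claim that it is exact for each individual overgroup $G$.

All three results follow from one theorem on actions on trees, stated in the next section. Its proof uses neither invariant orders nor the Atiyah conjecture. We express ranks as dimensions of spaces of flows and maximise a certain functional over random spaces of flows. We then show that a maximiser can be chosen non-random, and that such a maximiser comes from subgroups.

Several ideas have earlier sources.

- Von Neumann dimension was applied to this problem by Mineyev [Mi12a] and Jaikin-Zapirain [JZ17].
- Symmetric maximisers of supermodular functions are central to Friedman's proof [Fr14] and to Hamidoune's method of atoms [Ha96].
- Our passage from invariant subspaces to subgroups is a counterpart of Jaikin-Zapirain's theorem on $L^2$-closures in free groups [JZ24], although the proof is different. See [Sh26] for a related inequality for polymatroids.
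- The lattice and algebra structures on functions of finite energy are classical [So94].

## 1. Main theorem

Trees are directed, and actions preserve directions. Let $G$ act on a tree $T$ with finite edge stabilisers, and let $H$ be a subgroup. We write $H_c$ for the stabiliser in $H$ of a cell $c$, that is, of a vertex or an edge. A subforest $\Delta\subseteq T$ is *$H$-finite* if it is a union of finitely many $H$-orbits of cells. Its *excess* is
$$\operatorname{ex}_H(\Delta)=\sum_e\frac1{|H_e|}-\sum_v\frac1{|H_v|},$$
where $e$ and $v$ run over representatives of the orbits of edges and vertices of $\Delta$, and $1/\infty=0$. The *rank* $\rho(H)\in[0,\infty]$ is the supremum of the excesses of all $H$-finite subforests, including the empty one. Put
$$\rho(A,B)=\sum_{s\in S}\rho(A\cap sBs^{-1}),\qquad \mu=\inf\{\rho(H)\mid H\subseteq G,\ \rho(H)>0\}.$$
We assume that some subgroup has positive rank, since otherwise there is nothing to prove. Then $\mu<\infty$: by the rank lemma of Section 2, the stabiliser of a suitable component of a forest of positive excess has finite positive rank.

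**Main theorem.** *Let a group $G$ act on a tree with finite edge stabilisers. Then, for all subgroups $A$ and $B$,*
$$\mu\cdot\rho(A,B)\le\rho(A)\cdot\rho(B).$$
*The number $\mu$ cannot be replaced by a larger one.*

The last assertion is seen by taking $A=B$ of positive rank close to $\mu$. The inequality will be deduced from a more precise fact.

**Extremal-subgroup theorem.** *Suppose in addition that $G$ is countable, that $T$ is $G$-finite, and that $T$ contains an $A$-finite subtree and a $B$-finite subtree. If $k>0$ and $\rho(A,B)>k\rho(B)$, then there is a subgroup $H$ such that*
$$0<k\rho(H)<\rho(A,H)\le\rho(A).$$

This gives information even for a finitely generated noncyclic subgroup $A$ of a finitely generated free group. Ivanov [Iv18] showed that $\sup_B\rho(A,B)/\rho(B)$ is rational and attained. By the theorem, it is attained at a subgroup $H$ with $\rho(H)\le\rho(A,H)\le\rho(A)$.

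We now derive the results of the Introduction, using the rank lemma.

**Virtually free groups.** Such a group acts on a tree with finite vertex stabilisers [DD89, Theorem IV.1.6]. Free subgroups act freely, so $\rho=\overline{\rm rk}$ on them. The rank is multiplicative in the index, so $\rho=\overline{\rm rk}$ on all subgroups. The finite ranks are fractions with denominators at most $|G{:}F|$. Hence the infimum $\mu$ is attained, and $1/\mu\le|G{:}F|$.

If $\overline{\rm rk}(H)=\mu$ and $A=B$ is a free normal subgroup of index $n$ in $H$, then the double cosets inside $H$ already contribute $n^2\mu$. This gives equality.

Deleting an orbit of vertices of valence at most one, together with the adjacent edges, does not decrease the excess. So a subgroup $H$ of positive rank has a forest of positive excess with all valences at least two. Its excess is $\sum_v(\deg v-2)/(2|H_v|)$, which gives the other bound on $1/\mu$.

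**Free products.** Let $T$ be the Bass–Serre tree. A finite connected subgraph of the graph of groups $T/H$ has excess $-1+\sum_j(1-1/n_j)$. Here there is one term for each nontrivial vertex group, of order $n_j$, and one term with $n_j=\infty$ for each independent cycle. Suppose that the excess is positive, so that there are at least two terms.

- If $\beta=1$, then the excess is at least $1-2/q=1/\theta$, where $q=\infty$ is allowed.
- If $\beta=2$, then either some $n_j\ge q$ or there are at least three terms. So the excess is at least $1/2-1/q=1/(2\theta)$.

Thus $1/\mu\le\beta\theta$. The same formula shows that $\rho(H)=\overline{\rm Kr}(H)$ if all nontrivial vertex stabilisers in $H$ are infinite. This already covers the Dicks–Ivanov conjecture and all torsion-free free products.

For general subgroups, pass to the free product $\hat G$ of the groups $G_i\times\mathbb Z$. It has the same $\beta$ and $\theta$, and its tree $\hat T$ contains $T$. The retraction $\pi:\hat G\to G$ induces an equivariant retraction $\hat T\to T$. For $H\subseteq G$, replace each nontrivial vertex group $H_v$ of $T/H$ by $H_v\times\mathbb Z$. The new graph of groups immerses in $\hat T/\hat G$ in the sense of [Ba93]. It therefore defines a subgroup $\hat H\subseteq\hat G$ with $\pi(\hat H)=H$ and $\rho(\hat H)=\overline{\rm Kr}(H)$.

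Put $C=A\cap sBs^{-1}$ and $C'=\hat A\cap s\hat Bs^{-1}$. Then $C'\supseteq\hat C$ and $\pi(C')=C$. Hence the quotient of $C'T$ by $C'$ has underlying graph $T/C$, with infinite vertex groups wherever $C_v\ne1$. So $\rho(C')\ge\overline{\rm Kr}(C)$. Applying $\pi$ also shows that the elements of $S$ lie in distinct double cosets of $\hat A$ and $\hat B$. The main theorem for $\hat A$ and $\hat B$ now gives the result.

**Virtually free products.** The number $\mathbf r(H)$ is the sum of $\overline{\rm Kr}(F_x)$ over the $F$-orbits of points $x\in G/H$. Hence $\sum_s\mathbf r(A\cap sBs^{-1})$ is the sum of $\overline{\rm Kr}(F_x\cap F_y)$ over the $F$-orbits in $G/A\times G/B$. The orbits inside $Fx\times Fy$ correspond to the double cosets of $F_x$ and $F_y$ in $F$. Apply the theorem on free products to each pair of orbits $Fx$, $Fy$, and add the inequalities.

## 2. Ranks and flows

Let $E$ be the edge set of $T$. An edge $e$ goes from $e^-$ to $e^+$. All Hilbert spaces are real, and von Neumann dimension [Lü02, Chapter 1] is that of the complexification.

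If $\Delta$ is $H$-finite, then its vertices with finite stabiliser in $H$ have bounded valence in $\Delta$. Let $Z(H,\Delta)$ be the space of all $w\in\ell^2(E)$ that vanish outside $\Delta$ and satisfy
$$\operatorname{div}w(v):=\sum_{e^+=v}w(e)-\sum_{e^-=v}w(e)=0$$
at every such vertex.

**Rank lemma.**

1. *If $\Delta$ is $H$-finite, then $\operatorname{ex}_H(\Delta)\le\dim_HZ(H,\Delta)\le\rho(H)$.*
2. *The rank of $H$ does not change when $T$ is replaced by an $H$-invariant subtree $T'$. If $T'$ is $H$-finite, then $\rho(H)=\dim_HZ(H,T')=\max(0,\operatorname{ex}_H(T'))$.*
3. *If $K$ has finite index in $H$, then $\rho(K)=|H{:}K|\cdot\rho(H)$.*

**Proof.** The divergence is a bounded equivariant operator from $\ell^2$ of the edges of $\Delta$ to $\ell^2$ of the vertices of $\Delta$ with finite stabiliser. The orthogonal complement of its image is spanned by the indicators of the finite components that have finite stabiliser. By additivity of dimension, $\dim_HZ(H,\Delta)$ is the excess of $\Delta$ with these components deleted. Their excess is negative. This proves 1 and the last equality in 2.

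Send each edge outside $T'$ to its end farther from $T'$. This map is injective and equivariant, so $\operatorname{ex}_H(\Delta)\le\operatorname{ex}_H(\Delta\cap T')$. If $T'$ is $H$-finite, then also $Z(H,\Delta\cap T')\subseteq Z(H,T')$. Together with 1, this proves 2.

On passing from $H$ to $K$, the excess of an $H$-finite forest is multiplied by the index. Conversely, a $K$-finite forest $\Delta$ satisfies
$$\operatorname{ex}_K(\Delta)\le\dim_KZ(K,H\Delta)=|H{:}K|\dim_HZ(H,H\Delta)\le|H{:}K|\,\rho(H).\qquad\square$$

## 3. Markov subspaces

In this section $T$ is any countable tree. Let $\mathbf D$ be the space of real functions $\phi$ on the vertices such that $d\phi(e)=\phi(e^+)-\phi(e^-)$ belongs to $\ell^2(E)$. It is a Hilbert space with squared norm $\phi(o)^2+\|d\phi\|^2$, where $o$ is a fixed vertex. The map $d$ identifies $\mathbf D/\mathbb R$ with $\ell^2(E)$. Closed subspaces are weakly closed, and we have the following criterion.

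**(W)** *If $\phi_n\to\phi$ pointwise and the norms $\|d\phi_n\|$ are bounded, then $\phi_n\to\phi$ weakly.*

In particular, every $\phi\in\mathbf D$ is the weak limit of its truncations $\max(-n,\min(\phi,n))$.

Let $\psi_e$ be the indicator of the component of $T\setminus e$ containing $e^+$. The span $\mathbf C$ of $1$ and all $\psi_e$ consists of the functions with finitely supported differential. It is an algebra, it is dense in $\mathbf D$, and it acts on $\mathbf D$ by bounded operators. Fix an exhaustion of $T$ by finite subtrees $T_n$, with nearest-point projections $r_n$. Then $\psi\circ r_n\in\mathbf C$ for every function $\psi$.

Write $w[\phi]=\langle w,d\phi\rangle$. For $V\subseteq\ell^2(E)$ and $N\subseteq\mathbf D$, let $V^\circ\subseteq\mathbf D$ and $N^\perp\subseteq\ell^2(E)$ be the annihilators under this pairing. Subspaces of $\ell^2(E)$ are always closed, and their sum means the closure of the algebraic sum. The *support* of $V$ is the set of edges at which some element of $V$ is nonzero.

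- A subspace $V$ is *Markov* if $\phi\in V^\circ$ implies $|\phi|\in V^\circ$. Thus $V^\circ$ is a vector lattice containing the constants.
- A *block* is a subspace $N^\perp$, where $N$ is a subspace of $\mathbf D$ with $\mathbf CN\subseteq N$. We may and shall take $N$ closed. Then $(N^\perp)^\circ=\mathbb R+N$.

By (W), the closure of a vector sublattice of $\mathbf D$ is a sublattice. So arbitrary sums and decreasing intersections of Markov subspaces are Markov.

If $\Delta$ is an $H$-finite subtree, then $Z(H,\Delta)$ is a block. Indeed, it is the annihilator of the functions whose restriction to $\Delta$ is finitely supported and vanishes at the vertices with infinite stabiliser. The whole space $\ell^2(E)$ is also a block.

**Block lemma.** *Let $K=N^\perp$ be a block.*

1. *If $\eta\in N$, $\zeta\in\mathbf D$ and $|\zeta|\le|\eta|$, then $\zeta\in N$.*
2. *If $V$ is Markov, then so is $V\cap K$. In particular, $K$ is Markov.*
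3. *If $e\notin\operatorname{supp}K$, then $N$ contains $\psi_e\mathbf D$ or $(1-\psi_e)\mathbf D$. Consequently, the support of a nonzero block is the edge set of a subtree.*

**Proof.** 1. Write $\zeta=\psi\eta$ with $|\psi|\le1$. The function $(\psi\circ r_n)\eta\in N$ equals $\zeta$ on $T_n$. On the other edges its differential is at most $|d\eta|$ in absolute value. Apply (W).

2\. The space $(V\cap K)^\circ$ is the closure of $V^\circ+N$. For $\phi\in V^\circ$ and $\eta\in N$, part 1 gives $|\phi+\eta|-|\phi|\in N$. So $V^\circ+N$ is a lattice.

3\. We have $\psi_e\in K^\circ$, so $\psi_e-c\in N$ for some constant $c$. Multiplying by $\psi_e$ and by $1-\psi_e$, we find that $N$ contains $(1-c)\psi_e$ and $c(1-\psi_e)$. Hence it contains $\psi_e$ or $1-\psi_e$, and the first assertion follows from the density of $\mathbf C$. So the support lies on one side of each edge outside it, which means that it is connected. $\square$

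For a subspace $V$ and an edge $e$, put
$$I_e=\{\phi\in V^\circ\mid\psi_e\phi\in V^\circ\},\qquad m_e(V)=\dim(V^\circ/I_e).$$
We call $m_e(V)$ the *width* of $V$ at $e$. It is the rank of the bilinear form $w[\psi_e\phi]$ on $V\times V^\circ$. Taking $\phi=1$ shows that $m_e(V)\ge1$ on the support of $V$.

**Width lemma.**

1. $m_e(V+U)+m_e(V\cap U)\le m_e(V)+m_e(U)$.
2. *If $V$ is the sum of an increasing sequence $V_n$, or the intersection of a decreasing one, then $m_e(V)\le\liminf m_e(V_n)$. In particular, width is countably subadditive.*
3. *A block $K$ has width one on its support. If $e\notin\operatorname{supp}K$, then all subspaces of $K$ have width zero at $e$.*

**Proof.** For any linear subspace $D\subseteq\mathbf D$, put $I(D)=\{\phi\in D\mid\psi_e\phi\in D\}$. The dimension of $D/I(D)$ is the least dimension of a space $Y$ with $\psi_eD\subseteq D+Y$. So it does not increase on passing to the closure of $D$. Take $D=V^\circ$, $D'=U^\circ$, $I=I(D)$ and $I'=I(D')$. Then $I(D\cap D')=I\cap I'$ and $I(D+D')\supseteq I+I'$. Part 1 follows from the exact sequence
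$$0\to(D\cap D')/(I\cap I')\to D/I\oplus D'/I'\to(D+D')/(I+I')\to0.$$

The width is the rank of the operator $\operatorname{pr}_V\circ\, d\circ\psi_e\circ\operatorname{pr}_{V^\circ}$, where $\operatorname{pr}$ denotes orthogonal projection. Along a monotone sequence these operators converge strongly, and rank is lower semicontinuous. This proves 2.

If $K=N^\perp$, $w\in K$ and $\eta\in N$, then $w[\psi_e(c+\eta)]=c\,w(e)$. This and part 3 of the block lemma prove 3. $\square$

Now let $V$ be Markov, with all widths finite. A *character* is a continuous linear functional $\chi$ on $V^\circ$ with $\chi(1)=1$ and $\chi(|\phi|)=|\chi(\phi)|$. Let $P_e$ be the set of characters vanishing on $I_e$, and put $P=\bigcup_eP_e$. Each $\chi\in P$ defines a block
$$V_\chi=(\mathbf C\cdot\ker\chi)^\perp\subseteq V.$$

Every continuous piecewise linear function $f(t)$ is a linear combination of $1$, $t$ and functions $|t-c|$. Therefore $f(\phi)\in V^\circ$ and $\chi(f(\phi))=f(\chi(\phi))$ for $\phi\in V^\circ$. Approximating $t^2$ on a bounded interval and using (W), we see that the bounded elements of $V^\circ$ form an algebra, on which characters are multiplicative. Also $|\chi(\phi)|\le\sup|\phi|$.

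**Character lemma.**

1. *The set $P_e$ is a basis of the space dual to $V^\circ/I_e$. Hence the formula*
$$w[\psi_e\phi]=\sum_{\chi\in P_e}w_\chi(e)\,\chi(\phi)\qquad(w\in V,\ \phi\in V^\circ)\tag{1}$$
*defines continuous functionals $w\mapsto w_\chi(e)$ on $V$. We put $w_\chi(e)=0$ for $\chi\notin P_e$.*
2. *If $w\in V_\chi$, then $w_\chi=w$, and $w_{\chi'}=0$ for $\chi'\ne\chi$. In particular, $e\in\operatorname{supp}V_\chi$ implies $\chi\in P_e$.*
3. *Let $K$ be a block and $w\in V\cap K$. Then all $w_\chi$ vanish outside $\operatorname{supp}K$. If*
$$\sum_e m_e(V)\sum_\chi w_\chi(e)^2<\infty,\tag{2}$$
*then $w_\chi\in V_\chi\cap K$ for all $\chi$, and $w=\sum_\chi w_\chi$ in $\ell^2(E)$.*

**Proof.** 1. If $\phi\in I_e$, $\phi'\in V^\circ$ and $|\phi'|\le|\phi|$, then
$$\psi_e\phi'=\max\bigl(-|\psi_e\phi|,\ \min(\phi',|\psi_e\phi|)\bigr)\in V^\circ.$$
So $I_e$ is a closed order ideal, and $V^\circ/I_e$ is a vector lattice. This lattice is Archimedean. Indeed, if $n\phi\le\phi'$ modulo $I_e$ for all $n$, then $(\phi-\phi'/n)^+\in I_e$, and $\phi^+\in I_e$ by (W).

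A finite-dimensional Archimedean vector lattice is isomorphic to $\mathbb R^m$ with the coordinatewise order (Yudin's theorem, see [Sch74, Chapter II]). Each coordinate is positive at $1$, since otherwise it would vanish on all bounded functions and hence everywhere. The normalised coordinates are exactly the elements of $P_e$. The left-hand side of (1) vanishes for $\phi\in I_e$, so it has a unique expansion in this basis.

2\. For $w\in V_\chi$ we have $w[\psi_e\phi]=w(e)\chi(\phi)$. If $w(e)\ne0$, then $\chi$ vanishes on $I_e$. Now compare with (1).

3\. Let $K=N^\perp$. For $e\notin\operatorname{supp}K$, the left-hand side of (1) is zero by part 3 of the block lemma. This gives the first assertion.

Formula (1) with $\phi=1$ gives $w(e)=\sum_\chi w_\chi(e)$. By (2) and the Cauchy–Schwarz inequality, $\sum_\chi|w_\chi|\in\ell^2(E)$. So $w=\sum_\chi w_\chi$ in $\ell^2(E)$, and for bounded $\phi\in V^\circ$ we may put $w^\phi=\sum_\chi\chi(\phi)w_\chi\in\ell^2(E)$. We claim that
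$$w^\phi[\psi]=w[\phi\psi]\qquad\text{for all bounded }\psi\in\mathbf D.\tag{3}$$
For $\psi=\psi_e$ this is (1), and for $\psi=1$ both sides vanish. So (3) holds on $\mathbf C$. The general case follows by applying (W) to $\psi\circ r_n$ and $\phi\cdot(\psi\circ r_n)$.

Fix $\chi$ and enumerate the other elements of $P$. For each of them, $\chi'$, some function in $V^\circ$ has value $1$ at $\chi$ and value $0$ at $\chi'$. Taking minima and cutting off, we get functions $\phi_n\in V^\circ$ with $0\le\phi_n\le1$, whose values are $1$ at $\chi$ and $0$ at the first $n$ other characters. By dominated convergence, $w^{\phi_n}\to w_\chi$.

If $\eta\in N$ is bounded, then $\phi_n\eta\in N$ by the block lemma. So (3) gives $w_\chi[\eta]=\lim w[\phi_n\eta]=0$. If $\zeta\in\ker\chi$ is bounded and $\psi\in\mathbf C$, then
$$w_\chi[\zeta\psi]=\lim w[\phi_n\zeta\psi]=\lim w^{\phi_n\zeta}[\psi]=\chi(\zeta)\,w_\chi[\psi]=0.$$
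Truncations preserve both $N$ and $\ker\chi$, so the boundedness assumptions can be dropped. Thus $w_\chi\in K\cap V_\chi$. $\square$

## 4. Random subspaces

In this section and the next, we assume the hypotheses of the extremal-subgroup theorem on $G$, $T$ and $A$.

Random objects are defined on standard probability spaces $\Omega$ with measure-preserving $G$-actions. They are always Borel and equivariant, and statements about them hold almost surely. We freely enlarge $\Omega$ by taking products or attaching independent labels. The constructions of Section 3 are Borel and commute with $G$. In particular, the characters in $P$ form a random countable $G$-set.

Let $J$ be a random countable $G$-set with an equivariant map to $E$. For a random closed subspace $U\subseteq\ell^2(J)$, put
$$\dim U=\sum_{e\in E/G}\frac1{|G_e|}\,\mathbb E\sum_{j\mapsto e}\langle\operatorname{pr}_U1_j,1_j\rangle.$$
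This is the von Neumann dimension over $L^\infty(\Omega)\rtimes G$. We use its standard properties (see [Lü02], [Ga02]).

- **(D1)** It is additive, vanishes only on the zero subspace, and is continuous along increasing sequences and along decreasing sequences of finite dimension.
- **(D2)** For a closed densely defined equivariant operator $f$ on $U$, we have $\dim U=\dim\ker f+\dim\overline{\operatorname{im}f}$.
- **(D3)** The closed span of an equivariant family of vectors indexed by $J$ has dimension at most $\dim\ell^2(J)$.

Property (D3) expresses the fact that a vector fixed by a projection $p$ of the algebra generates a module of dimension at most the trace of $p$.

**Density lemma.** *Let $U$ and $\ell^2(J)$ have finite dimension, and let $(\lambda_j)_{j\in J}$ be an equivariant family of continuous linear functionals on $U$. Then the vectors $u$ with $\sum_j\lambda_j(u)^2<\infty$ are dense in $U$.*

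**Proof.** Write $\lambda_j=\langle\cdot,\xi_j\rangle$ with $\xi_j\in U$. The graph $\{(u,(\lambda_j(u))_j)\}\subseteq U\oplus\ell^2(J)$ is the orthogonal complement of the vectors $(\xi_j,-1_j)$. By (D3), its dimension is at least $\dim U$. It projects injectively to $U$, so the image is dense by (D1) and (D2). $\square$

A *family* $(U_j)$ is a random equivariant countable family of subspaces of $\ell^2(E)$. We write $\dim[U_j]$ for the dimension of its external orthogonal sum. For a non-random family of translates $(gU)_{gH\in G/H}$ of an $H$-invariant subspace $U$, this number is $\dim_HU$.

Suppose that each edge lies in finitely many supports. Then the summation map from $\bigoplus U_j$ to $\ell^2(E)$, defined on finitely supported vectors, is closable. So (D2) gives
$$\dim\sum U_j\le\dim[U_j].\tag{4}$$

Fix an $A$-finite subtree $T_A$ and put $K_x=gZ(A,T_A)$ for $x=gA\in G/A$. Each edge lies in boundedly many translates of $T_A$ indexed by $G/A$, and $\dim[K_x]=\rho(A)$ by the rank lemma. Fix $k,\delta>0$. For a family $(U_j)$, put
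$$h[U_j]=\dim[U_j\cap K_x]_{j,x},\qquad m[U_j]=\sum_{e\in E/G}\frac1{|G_e|}\,\mathbb E\sum_jm_e(U_j),$$
$$\Phi[U_j]=h[U_j]-k\dim[U_j]-\delta\,m[U_j].$$
If $m[U_j]<\infty$, then each edge lies in finitely many supports and all three terms are finite. For a single random subspace $V$, we write $h(V)$, $m(V)$ and $\Phi(V)$. Note that $h(V)\le\rho(A)$.

Call a random subspace $V$ *admissible* if it is Markov, lies in $Z(G,T)$, and has $m(V)<\infty$. Let $\Phi^*\in[0,\rho(A)]$ be the supremum of $\Phi$ over all admissible subspaces.

**Splitting lemma.** *Let $V$ be admissible, let $(U_\chi)_{\chi\in P}$ be a family with $U_\chi\subseteq V_\chi$, and put $U=\sum U_\chi$. Then*
$$\dim U=\dim[U_\chi],\qquad h(U)\ge h[U_\chi],\qquad m(U)\le m[U_\chi].$$
*If $U_\chi=V_\chi$ for all $\chi$, then $U=V$ and all three relations are equalities.*

**Proof.** The closure of the summation map $\bigoplus U_\chi\to U$ is injective, because the continuous functionals $w\mapsto w_\chi(e)$ recover the summands. The same holds for the maps $\bigoplus_\chi(U_\chi\cap K_x)\to U\cap K_x$. So (D2) gives the first two relations. The third is the subadditivity of width.

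Apply the density lemma to $\bigoplus_x(V\cap K_x)$ and the functionals
$$(w^x)_x\mapsto\sqrt{m_e(V)}\;(w^x)_\chi(e),\qquad e\in\operatorname{supp}K_x,\ \chi\in P_e.$$
The index set gives a space of finite dimension, since $m(V)<\infty$. Hence the vectors satisfying (2) are dense in each $V\cap K_x$. By the character lemma, $V\cap K_x=\sum_\chi(V_\chi\cap K_x)$, and (D2) gives $h(V)=h[V_\chi]$. The same argument with the single block $\ell^2(E)$ in place of the $K_x$ gives $V=\sum V_\chi$. Finally, $\sum_\chi m_e(V_\chi)\le|P_e|=m_e(V)$. $\square$

The intersection of two Markov subspaces need not be Markov. We therefore add one block at a time, in random order.

**Block-adding lemma.** *Let $V_0$ be admissible, and let $(L_y)$ be a family of blocks in $Z(G,T)$ with $m[L_y]<\infty$. Give the blocks independent uniform labels $t_y\in[0,1]$, and put*
$$V_t=V_0+\sum_{t_y<t}L_y,\qquad W_y=L_y\cap V_{t_y}.$$
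*Then $V_1$ is admissible, $m[W_y]<\infty$, and*
$$\Phi(V_1)\ge\Phi(V_0)+\Phi[L_y]-\Phi[W_y].$$

**Proof.** We estimate the three terms of $\Phi$ separately.

*Width.* Fix $e$. Only finitely many blocks have $e$ in their support. For all the others, $L_y$ and $W_y$ have width zero at $e$, so adding any set of them does not increase $m_e$. For each of the finitely many remaining blocks,
$$m_e(V_{t_y}+L_y)+m_e(W_y)\le m_e(V_{t_y})+m_e(L_y).$$
Adding these inequalities in the order of the labels and averaging, we get
$$m(V_1)+m[W_y]\le m(V_0)+m[L_y].$$
In particular, $V_1$ is admissible and $m[W_y]<\infty$.

*The term $h$.* Let $U_{xy}$ be the closure of the projection of $L_y\cap K_x$ to the orthogonal complement of $V_{t_y}\cap K_x$. The kernel of this projection is $W_y\cap K_x$, so $\dim[U_{xy}]=h[L_y]-h[W_y]$. The space $U_{xy}$ lies in $V_t\cap K_x$ for every $t>t_y$. Hence, for fixed $x$, the spaces $U_{xy}$ are orthogonal to each other and to $V_0\cap K_x$, and they lie in $V_1\cap K_x$. Therefore
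$$h(V_1)\ge h(V_0)+h[L_y]-h[W_y].$$

*Dimension.* Let $V_t^y$ be defined as $V_t$, but with $L_y$ omitted, and put $f(t)=\dim[L_y\cap V_t^y]$. This function is bounded and nondecreasing. The space $V_t^y$ does not depend on $t_y$, and it equals $V_t$ when $t\le t_y$. So Fubini's theorem gives $\dim[W_y]=\int_0^1f$.

Fix an integer $n$. The space $V_{(i+1)/n}$ is the sum of $V_{i/n}$ and the spaces $L_y\ominus(L_y\cap V_{i/n})$ with $i/n\le t_y<(i+1)/n$. By (4) and the same independence,
$$\dim V_{(i+1)/n}\le\dim V_{i/n}+\frac1n\bigl(\dim[L_y]-f(i/n)\bigr).$$
Summing over $i$ and letting $n\to\infty$, we obtain
$$\dim V_1\le\dim V_0+\dim[L_y]-\dim[W_y].$$
The three estimates together prove the lemma. $\square$

**Maximiser lemma.** *There is a non-random, hence $G$-invariant, admissible subspace $R$ with $\Phi(R)=\Phi^*$.*

**Proof.** Let $V$ and $V'$ be admissible. Apply the block-adding lemma to $V$ and the family $(V'_\chi)$. The resulting spaces $W_\chi\subseteq V'_\chi$ are Markov by the block lemma, so their sum is admissible. By the splitting lemma,
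$$\Phi[V'_\chi]=\Phi(V'),\qquad\Phi[W_\chi]\le\Phi\Bigl(\sum W_\chi\Bigr)\le\Phi^*.$$
Hence
$$\Phi(V+V')\ge\Phi(V)+\Phi(V')-\Phi^*.\tag{5}$$

Next, let $U_n$ be a monotone sequence of admissible subspaces with limit $U$ and with $\Phi(U_n)$ bounded below. Since $\delta m(U_n)\le\rho(A)-\Phi(U_n)$, the numbers $m(U_n)$ are bounded. By (D1), the width lemma and Fatou's lemma,
$$\dim U=\lim\dim U_n,\qquad h(U)\ge\lim h(U_n),\qquad m(U)\le\liminf m(U_n).$$
So $U$ is admissible and $\Phi(U)\ge\limsup\Phi(U_n)$.

Choose independent admissible subspaces $V^1,V^2,\dots$ with $\Phi(V^i)\ge\Phi^*-2^{-i}$. By (5) and the preceding paragraph, $R_n=\sum_{i\ge n}V^i$ is admissible and $\Phi(R_n)\ge\Phi^*-2^{1-n}$. Therefore $R=\bigcap_nR_n$ is admissible and $\Phi(R)=\Phi^*$. The matrix entries of $\operatorname{pr}_R$ are tail random variables of the sequence $(V^i)$. By Kolmogorov's zero–one law, they are constant. $\square$

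## 5. Invariant subspaces and subgroups

**Stabiliser lemma.** *Let $R$ be a non-random admissible subspace, let $\chi\in P$ satisfy $R_\chi\ne0$, and let $H$ be the stabiliser of $\chi$ in $G$. Then the support of $R_\chi$ spans an $H$-finite subtree $\Delta$, and $R_\chi=Z(H,\Delta)$. Moreover, $H_v=G_v$ for every vertex $v$ of $\Delta$ with infinite $H_v$.*

**Proof.** The pairs $(\chi',e)$ with $\chi'\in P_e$ form finitely many $G$-orbits. So the support of $R_\chi$ consists of finitely many $H$-orbits. It is connected by the block lemma.

Let $w\in R_\chi$, and let $v$ be a vertex of $\Delta$ with finite $H_v$. Remove from $T$ the finitely many edges of $\Delta$ at $v$, and let $\psi\in\mathbf C$ be the indicator of the component containing $v$. For $\zeta\in\ker\chi$,
$$0=w[\psi\zeta]=\zeta(v)\operatorname{div}w(v).$$
If $\operatorname{div}w(v)\ne0$, then $\chi$ is evaluation at $v$, so $G_v=H_v$ is finite. This contradicts $R\subseteq Z(G,T)$. Hence $R_\chi\subseteq Z(H,\Delta)$.

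For the converse, apply the density lemma to the subspace $dR^\circ\subseteq\ell^2(E)$ and the functionals
$$d\phi\mapsto\phi(e^\pm)-\chi'(\phi),\qquad e\in E,\ \chi'\in P_e.$$
It shows that the functions $\zeta\in\ker\chi$ with
$$\sum_{e\in\Delta}\bigl(\zeta(e^-)^2+\zeta(e^+)^2\bigr)<\infty$$
are dense in $\ker\chi$. A vertex $v$ of $\Delta$ with infinite $H_v$ has infinite valence in $\Delta$, so all these functions vanish at $v$. Thus $\chi$ is evaluation at $v$, and $H_v=G_v$.

For such a function $\zeta$, any $\psi\in\mathbf C$ and any $w\in Z(H,\Delta)$, the series $\sum_e w(e)\,(\psi\zeta)(e^\pm)$ converge absolutely. Grouping the terms by vertices gives
$$w[\psi\zeta]=\sum_{v\in\Delta,\ |H_v|<\infty}\psi(v)\zeta(v)\operatorname{div}w(v)=0.$$
By density, $w\in R_\chi$. $\square$

**Double-coset lemma.** *Let $T_B$ be a $B$-finite subtree, and put $L_y=gZ(B,T_B)$ for $y=gB\in G/B$. Then $h[L_y]\ge\rho(A,B)$. Equality holds if $B_v=G_v$ for every vertex $v$ of $T_B$ with infinite $B_v$.*

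**Proof.** The $G$-orbits in $G/A\times G/B$ correspond to the elements $s\in S$. The contribution of such an orbit to $h[L_y]$ is
$$\dim_C\bigl(Z(A,T_A)\cap sZ(B,T_B)\bigr),\qquad C=A\cap sBs^{-1}.$$
Put $\Delta=T_A\cap sT_B$. If $\Delta$ is empty, then this contribution is zero. In that case $C$ fixes the vertex of $T_A$ nearest to $sT_B$, so $\rho(C)=0$ too.

Otherwise $\Delta$ is a subtree. It is $C$-finite, because the triples $(gA,g'B,e)$ with $e$ an edge of $gT_A\cap g'T_B$ form finitely many $G$-orbits. Clearly
$$Z(C,\Delta)\subseteq Z(A,T_A)\cap sZ(B,T_B),$$
and the left-hand side has dimension $\rho(C)$ by the rank lemma. Under the additional hypothesis, $C_v$ is finite only if $A_v$ or $(sBs^{-1})_v$ is finite. The inclusion is then an equality. $\square$

## 6. Proof of the main theorem

**Proof of the extremal-subgroup theorem.** Let $(L_y)$ be the family from the double-coset lemma. Its blocks lie in $Z(G,T)$, and
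$$\dim[L_y]=\rho(B),\qquad m[L_y]<\infty,\qquad h[L_y]\ge\rho(A,B)>k\rho(B).$$
Choose $\delta>0$ so small that $\Phi[L_y]>0$.

Keep each block independently with probability $\varepsilon$, and let $V$ be the sum of the kept blocks. Then $V$ is admissible, $\dim V\le\varepsilon\dim[L_y]$, and $m(V)\le\varepsilon m[L_y]$.

Let $n$ bound the number of supports containing a given edge. For $e\in\operatorname{supp}L_y$, consider the event that $L_y$ is the only kept block with $e$ in its support. It has probability at least $\varepsilon(1-\varepsilon)^n$, and on this event
$$\langle\operatorname{pr}_{V\cap K_x}1_e,1_e\rangle\ge\langle\operatorname{pr}_{L_y\cap K_x}1_e,1_e\rangle\quad\text{for all }x.$$
For fixed $e$ these events are disjoint. So $h(V)\ge\varepsilon(1-\varepsilon)^nh[L_y]$, and $\Phi(V)>0$ for small $\varepsilon$. Hence $\Phi^*>0$.

Take $R$ from the maximiser lemma. By the splitting lemma, $\Phi[R_\chi]=\Phi(R)>0$. So some $G$-orbit of characters makes a positive contribution to $\Phi[R_\chi]$. Let $\chi$ belong to this orbit, and let $H$ be its stabiliser. Then $R_\chi\ne0$.

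By the stabiliser lemma and the rank lemma, the orbit contributes $\rho(H)>0$ to the dimension. By the double-coset lemma, it contributes exactly $\rho(A,H)$ to $h$. Therefore
$$0<k\rho(H)<\rho(A,H)\le h(R)\le\rho(A).\qquad\square$$

**Reduction of the main theorem to this case.** Suppose that $\mu\rho(A,B)>\rho(A)\rho(B)$, and put $C_s=A\cap sBs^{-1}$. There are a finite set $S_0\subseteq S$ and finite subforests $Q_s\subseteq T$ such that
$$\mu\sum_{s\in S_0}\operatorname{ex}_{C_s}(C_sQ_s)>\rho(A)\rho(B).\tag{6}$$
Choose a vertex $o$ and a finite subtree $Q$ containing $o$ and all $s^{-1}o$, $Q_s$ and $s^{-1}Q_s$ for $s\in S_0$.

Let $Q'$ be a finite subforest. Call a subgroup $H'\subseteq H$ *sufficient for $H$ on $Q'$* if

- cells of $Q'$ that lie in one $H$-orbit also lie in one $H'$-orbit, and
- for each cell $c$ of $Q'$, the groups $H'_c$ and $H_c$ are equal or are both infinite.

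In this case $\operatorname{ex}_{H'}(H'Q')=\operatorname{ex}_H(HQ')$, and every subgroup between $H'$ and $H$ is also sufficient. A sufficient subgroup can always be generated by countably many elements $g$ with $gQ'\cap Q'\ne\varnothing$.

Choose such generating sets $Y_A$ for $A$ on $Q$, $Y_B$ for $B$ on $Q$, and $Y_s$ for $C_s$ on $Q_s$. Put
$$A'=\langle Y_A,\ Y_s\ (s\in S_0)\rangle,\qquad B'=\langle Y_B,\ s^{-1}Y_ss\ (s\in S_0)\rangle,\qquad G'=\langle A',B',S_0\rangle.$$
Each generator $g$ satisfies $gQ\cap Q\ne\varnothing$. So $A'Q$, $B'Q$ and $T'=G'Q$ are trees, and they are $A'$-finite, $B'$-finite and $G'$-finite, respectively. The group $G'$ is countable. By the rank lemma, the ranks of its subgroups are the same for $T'$ as for $T$, and
$$\rho(A')=\max(0,\operatorname{ex}_A(AQ))\le\rho(A),\qquad\rho(B')=\max(0,\operatorname{ex}_B(BQ))\le\rho(B).$$

The elements of $S_0$ lie in distinct double cosets of $A'$ and $B'$, and $A'\cap sB's^{-1}$ is sufficient for $C_s$ on $Q_s$. Thus (6) gives $\mu\rho(A',B')>\rho(A')\rho(B')$, where the double cosets are taken in $G'$.

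Choose $k>\rho(A')/\mu$ with $k\rho(B')<\rho(A',B')$. The extremal-subgroup theorem, applied to $G'$ acting on $T'$, yields a subgroup $H$ with
$$0<\rho(H)<\rho(A')/k<\mu.$$
This contradicts the definition of $\mu$ and proves the main theorem. $\square$
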